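\documentclass[a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question*}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\leb}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\skp}[1]{\langle#1\rangle}

\title{Fréchet differentiability confined to a purely unrectifiable set.}
\author{Claude}
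\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a real-valued Lipschitz function on $\ell_p$, $1<p<2$, whose points of Fréchet differentiability meet every rectifiable curve in a set of length zero. Thus Preiss's differentiability theorem cannot be improved to a statement of positive measure on even one curve. The set is in fact uniformly purely unrectifiable, and for this conclusion the range $p<2$ is optimal. On Hilbert space the construction gives a Lipschitz function which is Fréchet non-differentiable almost everywhere on every two-dimensional Lipschitz surface.
\end{abstract}

\section{Introduction.}
For a Lipschitz function $f$ on a Banach space $X$, let $\Diff(f)$ denote the set of points where $f$ is Fréchet differentiable. Preiss~\cite{Preiss} proved that $\Diff(f)$ is dense whenever $f$ is real-valued and $X^*$ is separable. Unlike Rademacher's Theorem, or its extension to Gâteaux derivatives \cite[Chapter~6]{BL}, this is not an almost everywhere statement. The proof finds points of differentiability one at a time, and it is a basic problem to decide how many of them there must be.

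Lindenstrauss and Preiss~\cite{LP} obtained almost everywhere theorems in certain spaces, such as $c_0$, by measuring sets along infinite-dimensional surfaces. The monograph~\cite{LPT} of Lindenstrauss, Preiss and Ti\v{s}er develops the corresponding theory for curves and finite-dimensional surfaces. The least that one could ask of a general theorem of this kind is the following, where the curve is allowed to depend on the function.

\begin{question*}
Let $X^*$ be separable and $f\colon X\to\R$ be Lipschitz. Must $\Diff(f)$ meet some rectifiable curve in a set of positive length?
\end{question*}

In this paper we show that the answer is negative, even in uniformly convex spaces.

A set $S\subseteq X$ is called \emph{purely $k$-unrectifiable} if $\mathcal H^k(S\cap\gamma(\R^k))=0$ for every Lipschitz mapping $\gamma\colon\R^k\to X$. We omit $k$ when $k=1$. Following the Euclidean terminology of \cite{ACP,MP}, we call $S$ \emph{uniformly purely unrectifiable} if for every $x^*\in X^*$ of norm one and all $\delta,\varepsilon>0$ there is an open set $U\supseteq S$ such that
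\begin{equation}\label{eq:upu}
\leb(\gamma^{-1}(U))\leq\varepsilon\quad\text{for all $1$-Lipschitz $\gamma\colon[a,b]\to X$ with $(x^*\circ\gamma)'\geq\delta$ a.e.}
\end{equation}
Here $\leb$ is Lebesgue measure.

It has long been known that $\Diff(f)$ can be small. Preiss and Ti\v{s}er~\cite{PT} showed that in any separable space of infinite dimension it can be null on every straight line. Matou\v{s}ek and Matou\v{s}kov\'a~\cite{MM} found an equivalent norm on $\ell_2$ for which it is Aronszajn null. The strongest examples known to us are those of \cite[Chapter~14]{LPT}, which in $\ell_p$ concern surfaces of dimension $k>p$. The examples of \cite{PT} and \cite{LPT} come from $\sigma$-porous sets with very small complements, and such sets cannot decide the Question. Indeed, by \cite[Chapter~10]{LPT}, a $\sigma$-porous set is null on the typical $\mathcal C^1$ curve whenever $X^*$ is separable. In Hilbert space it is also null on the typical two-dimensional surface.

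\begin{theorem}\label{thm:curves}
Let $1<p<\infty$ and let $X$ be $\ell_p$ or $L_p[0,1]$.
\begin{enumerate}[(a)]
\item If $p<2$, there is a Lipschitz function $f\colon X\to\R$ such that $\Diff(f)$ meets every rectifiable curve in a set of length zero. Moreover, $\Diff(f)$ is uniformly purely unrectifiable.
\item If $p\geq2$, there is no Lipschitz function $f\colon X\to\R$ for which $\Diff(f)$ is uniformly purely unrectifiable.
\end{enumerate}
\end{theorem}

The substance of the theorem is part~(a). Part~(b) is a short deduction from the mean value estimate of \cite{LPT} for pairs of functions. We do not decide whether the word `uniformly' can be removed from~(b).

Our proof uses a scheme introduced in the plane by Csörnyei, Preiss and Ti\v{s}er~\cite{CPT} and simplified by Dymond~\cite{Dymond}. One adds perturbations of alternating sign and lowers their amplitude wherever the derivative threatens to become large. A martingale argument then shows that, along any curve, the amplitude almost never tends to zero. In those papers the perturbations live on thin strips, and the conclusion concerns only the points of a particular null set. We need a conclusion about every point of the space, and we have no strips to tell us the direction in which a curve is travelling.

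We replace the strips by vector fields $G_n\colon X\to\R^2$, each of which uses a fresh block of coordinates of $\ell_p$. The derivative $A_n$ of $G_n$ along a fixed plane is a symmetric matrix with trace $H_n\geq0$. The fresh coordinates allow us to place a non-trivial part of $G_n$ close to every point, and this forces $\sum_nH_n=\infty$ at all points of differentiability. On the other hand, the fields are chosen so that $H_n$ dominates both $\abs{A_n}^2$ and the $q$-th power of the derivative of $G_n$ in the fresh coordinates, where $1/p+1/q=1$. This is the step that needs $p<2$. It lets us form sums $\sum_nc_nA_n$ whose trace oscillates for ever, but whose action on the tangent of any given curve converges almost everywhere. A symmetric $2\times2$ matrix is determined by its trace and its action on one non-zero vector. Hence, along the curve, the sums stay bounded without converging, and this yields non-differentiability.

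The use of new dimensions at each stage goes back to \cite{PT}. The roles of the trace and of the condition on $p$ go back to the counterexamples to mean value estimates in \cite[Chapter~14]{LPT}.

The argument works equally well for surfaces. Let us say that $X$ has \emph{property $(A_p)$} if some bounded linear operator $X\to\ell_p$ maps a bounded sequence onto the unit vector basis. This holds whenever $\ell_p$ is isomorphic to a quotient of $X$. In particular, $L_p[0,1]$ has both $(A_p)$ and $(A_2)$ for $1<p<\infty$.

\begin{theorem}\label{thm:main}
Let $k\in\N$ and $1<p<k+1$, and let $X$ be a separable reflexive Banach space with property $(A_p)$. Then there is a Lipschitz function $f\colon X\to\R$ for which $\Diff(f)$ is purely $k$-unrectifiable. If $k=1$, this set is also uniformly purely unrectifiable.
\end{theorem}

For every $p$, this lowers the dimension of the surfaces from $k>p$ to $k>p-1$. In particular, there is a Lipschitz function on $\ell_2$ whose points of Fréchet differentiability meet every two-dimensional Lipschitz surface in a set of area zero.

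\section{Preliminaries and Notation.}
Until the end of Section~\ref{sec:pu} we fix $k$, $p$ and $X$ as in Theorem~\ref{thm:main}. Put
\[
d=k+1,\qquad q=\frac p{p-1},\qquad \kappa=\min\{kq,2d\}.
\]
The hypothesis $p<k+1$ says precisely that $\kappa>d$. Unless stated otherwise, $C$ denotes a constant depending only on $k$ and $p$, which may change from line to line. We write $\abs{\cdot}$ for the Euclidean norm of a vector or matrix, $e_1,\dots,e_d$ for the standard basis of $\R^d$, and $(b_l)$ for the unit vector basis of $\ell_p$. For a $d\times d$ matrix $M$ we abbreviate
\[
[M]:=\skp{Me_d,e_d}.
\]

\paragraph{Coordinates.} Take $Q\colon X\to\ell_p$ with $\norm Q\leq1$ and a bounded sequence $(y_l)$ with $Qy_l=b_l$. Partition $\N$ into infinite sets $E_0,E_1,E_2,\dots$. For $n\geq1$ let $Q_n\colon X\to\ell_p$ consist of the coordinates of $Q$ which belong to $E_n$, renumbered. Then
\begin{equation}\label{eq:blocks}
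\sum_{n=1}^\infty\norm{Q_nx}^p\leq\norm x^p,\qquad x\in X,
\end{equation}
and for every $n$ each $b_l$ is the image under $Q_n$ of a member of the sequence $(y_l)$.

The subspace $N=\bigcap_{n\geq1}\ker Q_n$ has infinite dimension, because it contains $y_l$ for $l\in E_0$. Therefore the operators $P\colon X\to\R^d$ with $P(N)=\R^d$ form a dense open subset of the separable space of all bounded operators $X\to\R^d$. Fix a sequence $(P_i)_{i\in\N}$ of such operators which is contained in, and dense in, the unit ball. Choose $u_i\in N$ with $P_iu_i=e_d$, and let $\pi_i\colon X\to\R^k$ consist of the first $k$ components of $P_i$.

Let $\cS$ be the class of bounded Lipschitz functions $g\colon X\to\R$ such that, for every $u\in N$, the directional derivative $\partial_ug$ exists everywhere and is Lipschitz on $X$. A smooth function of finitely many members of $\cS$ again belongs to $\cS$. We say that a vector or matrix valued mapping is in $\cS$ if its entries are. If $\partial_ug$ is $L$-Lipschitz, then
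\begin{equation}\label{eq:taylor}
\abs{g(x+su)-g(x)-s\,\partial_ug(x)}\leq L\norm us^2,\qquad x\in X,\ s\in\R.
\end{equation}

The next three lemmas produce the vector field from which everything will be built.

\begin{lemma}\label{lemma:F}
Let $h(z)=(1+\abs z^2)^{-\kappa/2}$ for $z\in\R^d$. There is an odd, smooth mapping $F\colon\R^d\to\R^d$, bounded together with each of its derivatives, such that $DF$ is symmetric,
\[
\tr DF=h\qquad\text{and}\qquad\abs F^q+\abs{DF}^2\leq Ch.
\]
\end{lemma}
\begin{proof}
Put $\phi(z)=\int_0^1h(sz)s^k\,ds$ and $F(z)=\phi(z)z$. Then $F$ is odd and
\[
F(z)=\int_0^1 sz\,h(sz)\,s^{k-1}\,ds .
\]
The mapping $z\mapsto zh(z)$ and all its derivatives are bounded, so the same holds for $F$. Moreover,
\[
\tr DF(z)=d\,\phi(z)+\skp{\nabla\phi(z),z}=\int_0^1\frac{\partial}{\partial s}\left(s^dh(sz)\right)ds=h(z).
\]
Since $\phi$ is radial, $DF$ is symmetric. Its eigenvalues are $\phi$, repeated $k$ times, and $h-k\phi$. From $\kappa>d$ we get
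\[
\phi(z)=\abs z^{-d}\int_0^{\abs z}(1+s^2)^{-\kappa/2}s^k\,ds\leq C(1+\abs z)^{-d},\qquad z\neq0.
\]
Hence $\abs F\leq C(1+\abs z)^{-k}$ and $\abs{DF}\leq C(1+\abs z)^{-d}$. The required inequality follows from $\kappa\leq kq$ and $\kappa\leq2d$.
\end{proof}

\begin{lemma}\label{lemma:labels}
There are sets $W_j\subseteq\ell_p$, $j\in\Z^d$, at mutual distance at least $3$, with the following property. For every $w\in\ell_p$ and $j\in\Z^d$ there is $l\in\N$ such that $w+10b_l\in W_j$.
\end{lemma}
\begin{proof}
Let $(w_m,j_m)_{m\in\N}$ enumerate the product of a countable dense subset of $\ell_p$ with $\Z^d$. Inductively choose $v_m=w_m+10b_{l_m}$ at distance at least $5$ from $v_1,\dots,v_{m-1}$. This is possible because the points $w_m+10b_l$, $l\in\N$, are more than $10$ apart, so that each earlier point excludes at most one value of $l$. Let $W_j$ be the union of the closed unit balls centred at those $v_m$ for which $j_m=j$. Given $w$ and $j$, take $m$ with $j_m=j$ and $\norm{w-w_m}\leq1$, and put $l=l_m$.
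\end{proof}

Let $\psi_j(w)=\max\{0,1-\dist(w,W_j)\}^p$. For $(z,w)\in\R^d\times\ell_p$ we define
\[
G(z,w)=\sum_{j}\psi_j(w)F(z-j),\qquad A(z,w)=\sum_j\psi_j(w)DF(z-j),\qquad H=\tr A .
\]
The supports of the functions $\psi_j$ are at mutual distance at least $1$. Thus, near any given point, at most one term of each sum is not identically zero.

\begin{lemma}\label{lemma:G}
\begin{enumerate}[(a)]
\item The mappings $G$, $A$, $H$ and their first derivatives with respect to $z$ are bounded and Lipschitz on $\R^d\times\ell_p$.
\item The matrix $A$ is symmetric, $0\leq H\leq1$ and $\abs A^2\leq CH$.
\item If $w\in W_j$, then $G(z,w)=F(z-j)$ and $H(z,w)=h(z-j)$.
\item Fix $(z,w)$ and write $G$, $A$, $H$ for the values at this point. As $(z',w')\to0$,
\begin{align*}
\abs{G(z+z',w+w')-G-Az'}&\leq CH^{1/q}\norm{w'}+o(\abs{z'}+\norm{w'}),\\
\abs{H(z+z',w+w')-H}&\leq CH\abs{z'}+CH^{1/q}\norm{w'}+o(\abs{z'}+\norm{w'}).
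\end{align*}
\end{enumerate}
\end{lemma}
\begin{proof}
Each $\psi_j$ is $p$-Lipschitz with values in $[0,1]$, so (a)--(c) follow from Lemma~\ref{lemma:F}. Since $\psi_j$ is the $p$-th power of a $1$-Lipschitz function and $(p-1)/p=1/q$, we have
\[
\abs{\psi_j(w+w')-\psi_j(w)}\leq p\,\psi_j(w)^{1/q}\norm{w'}+o(\norm{w'}).
\]
Part (d) now follows from the product rule and the inequalities $\abs F\leq Ch^{1/q}$, $h\leq h^{1/q}$ and $\abs{\nabla h}\leq Ch$.
\end{proof}

\section{Construction of a Function with Few Points of Differentiability.}
We will add together rescaled copies of $G$ and $H$. Their coefficients at a point $x$ are governed by two sequences. The first, $\tau_n(x)$, acts as a clock: it records how much trace has been accumulated at $x$, and it decides which operator $P_i$ is in use and with what sign. The second, $a^i_n(x)$, is the amplitude which keeps the sum Lipschitz.

\subsection{The function $f$.}
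Fix a sequence $(i(n))_{n\in\N}$ in which every natural number occurs infinitely often. For $\nu\in\N$ let $I_\nu=[2^\nu,\frac32\cdot2^\nu]$. Take a smooth function $\zeta\colon\R\to[0,1]$ with support in $(1,\frac32)$ and $\zeta(\frac54)=1$, and put
\[
\sigma_i(s)=\sum_{\nu\colon i(\nu)=i}\zeta(2^{-\nu}s).
\]
Then $0\leq\sigma_i\leq1$ and
\begin{equation}\label{eq:sigma}
\abs{\sigma_i'(s)}\leq C(1+s)^{-1},\qquad\abs{\sigma_i''(s)}\leq C(1+s)^{-2},\qquad s\geq0.
\end{equation}
Choose smooth functions $\chi_i\colon\R\to[0,1]$ such that $\chi_i=1$ on the intervals $I_\nu$ with $i(\nu)=i$, $\chi_i=0$ on the other intervals $I_\nu$, and $\chi_i>0$ elsewhere. Note that for each $s$ there is some $i$ with $\chi_i(s)>0$. Finally, let $\rho\colon\R\to\R$ be smooth with
\[
\max\{s,0\}\leq\rho(s)\leq\max\{s+1,0\}.
\]

We define by induction numbers $\lambda_n,r_n>0$, real functions $f_n$, non-negative functions $\tau_n$ and $\mu^i_n$, and symmetric matrix valued functions $M^i_n$. All of these functions belong to $\cS$, and for each $n$ only finitely many of the $M_n^i$ are non-zero. We start with $r_0=1$ and with $f_1$, $\tau_1$, $\mu_1^i$ and $M_1^i$ identically zero for all $i$.

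Suppose that $r_{n-1}$, $f_n$, $\tau_n$, $\mu^i_n$ and $M^i_n$ have been defined. Put
\[
a^i_n=\frac{2^{-i}}{1+\mu^i_n},\qquad c_n=\sigma_{i(n)}'(\tau_n),\qquad\alpha_n=a_n^{i(n)}c_n,\qquad\beta_n=e^{-\tau_n}\chi_{i(n)}(\tau_n).
\]
Let $L_n\geq1$ be a common Lipschitz constant of $c_n$, $\alpha_n$, $\beta_n$, of all the $M^i_n$, and of $\partial_{u_i}f_n$ for $i\leq n$. Choose an integer power $\lambda_n$ of $2$, and then $r_n$, so that
\begin{equation}\label{eq:scales}
\lambda_n\leq r_{n-1},\qquad L_n\lambda_n\leq2^{-n},\qquad r_n=2^{-n}\lambda_n.
\end{equation}
Let $G_n(x)$, $A_n(x)$ and $H_n(x)$ be the values of $G$, $A$ and $H$ at the point
\[
\left(P_{i(n)}x/r_n,\ Q_nx/r_n\right).
\]
These mappings belong to $\cS$ by Lemma~\ref{lemma:G}(a), because $Q_n$ vanishes on $N$. We set
\[
f_{n+1}=f_n+\varphi_n,\qquad\varphi_n=r_n\left(\alpha_n\skp{G_n,e_d}+\beta_nH_n\right),\qquad\tau_{n+1}=\tau_n+\chi_{i(n)}(\tau_n)H_n.
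\]
For $i=i(n)$ we set
\[
M^i_{n+1}=M^i_n+c_nA_n,\qquad\mu^i_{n+1}=\mu^i_n+\rho\left(\abs{M^i_{n+1}}^2-\mu^i_n\right),
\]
and for all other $i$ we leave $M^i_n$ and $\mu^i_n$ unchanged. This completes the induction.

Since $\abs{\varphi_n}\leq Cr_n$ and $r_{n+1}\leq2^{-n-1}r_n$, the functions $f_n$ converge uniformly to a function $f\colon X\to\R$, and
\begin{equation}\label{eq:tail}
\norm{f-f_n}_\infty\leq Cr_n.
\end{equation}

\paragraph{Properties of $\tau_n$.} In the following statements all functions are evaluated at the same, arbitrary, point of $X$.

\begin{lemma}\label{lemma:clock}
\begin{enumerate}[(a)]
\item If $\tau_n\in I_\nu$ and $i(n)\neq i(\nu)$, then $c_n=0$ and $\tau_{n+1}=\tau_n$.
\item $\sum_{n=1}^\infty\left(\abs{c_n}^q+c_n^2+\beta_n\right)H_n\leq C$.
\item For all $i$ and all $m\leq n$,
\[
\abs{\tr(M^i_n-M^i_m)-\left(\sigma_i(\tau_n)-\sigma_i(\tau_m)\right)}\leq\frac C{1+\tau_m}.
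\]
In particular, $\abs{\tr M^i_n}\leq C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is immediate from the choice of $\sigma_i$ and $\chi_i$. Since $0\leq\tau_{n+1}-\tau_n\leq1$, we have for every $b>1$
\begin{equation}\label{eq:riemann}
\sum_{n\geq m}(1+\tau_n)^{-b}(\tau_{n+1}-\tau_n)\leq2^b\int_{\tau_m}^\infty(1+s)^{-b}\,ds.
\end{equation}
If $c_n\neq0$, then $\chi_{i(n)}(\tau_n)=1$ and so $H_n=\tau_{n+1}-\tau_n$. Also $\beta_nH_n=e^{-\tau_n}(\tau_{n+1}-\tau_n)$. Hence (b) follows from \eqref{eq:sigma} and \eqref{eq:riemann}.

For (c), we claim that for all $i$ and $n$
\[
\tr(M^i_{n+1}-M^i_n)=\sigma_i'(\tau_n)(\tau_{n+1}-\tau_n).
\]
If $i=i(n)$, both sides equal $c_nH_n$. If $i\neq i(n)$, the left side is zero by definition and the right side is zero by (a). By \eqref{eq:sigma}, the right side differs from $\sigma_i(\tau_{n+1})-\sigma_i(\tau_n)$ by at most $C(1+\tau_n)^{-2}(\tau_{n+1}-\tau_n)$. It remains to sum these errors using \eqref{eq:riemann}.
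\end{proof}

\paragraph{Properties of $a^i_n$.} The main part of the derivative of $f_n$ is described by the matrices
\[
V^i_n=\sum_{m<n}a^i_m(M^i_{m+1}-M^i_m)=\sum_{m<n,\ i(m)=i}\alpha_mA_m.
\]

\begin{lemma}\label{lemma:amplitude}
\begin{enumerate}[(a)]
\item $\abs{V^i_n}\leq C2^{-i}$ for all $i$ and $n$.
\item If the sequence $(M^i_n(x))_n$ is bounded, then there is $a>0$ such that $V^i_n(x)-aM^i_n(x)$ converges as $n\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
We drop the superscript $i$. By induction and the choice of $\rho$, the sequence $(\mu_n)$ is non-decreasing and
\[
\abs{M_n}^2\leq\mu_n\leq1+\max_{m\leq n}\abs{M_m}^2.
\]
Summation by parts gives
\begin{equation}\label{eq:abel}
V_n=a_nM_n+\sum_{m<n}(a_m-a_{m+1})M_{m+1}.
\end{equation}
The numbers $\theta_m=2^ia_m=(1+\mu_m)^{-1}$ are non-increasing and lie in $(0,1]$. They satisfy $\abs{M_m}\leq\theta_m^{-1/2}$, whence $\abs{M_{m+1}}\leq\abs{M_m}+C\leq C\theta_m^{-1/2}$. Therefore
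\[
2^i\abs{V_n}\leq1+C\sum_m(\theta_m-\theta_{m+1})\theta_m^{-1/2}\leq1+C\int_0^1\theta^{-1/2}\,d\theta,
\]
which proves (a). Under the hypothesis of (b), the sequence $(\mu_n(x))$ is bounded, so $a_n(x)$ decreases to some $a>0$. Then $(a_n(x)-a)M_n(x)\to0$, and the series in \eqref{eq:abel} converges absolutely.
\end{proof}

\paragraph{Properties of $f$.} We combine Lemma~\ref{lemma:G}(d) with the product rule and the inequality $L_nr_n\leq2^{-n}$. For fixed $x$ and $n$ this gives, as $v\to0$,
\begin{multline}\label{eq:expansion}
\abs{\varphi_n(x+v)-\varphi_n(x)-\alpha_n\skp{A_nP_{i(n)}v,e_d}}\\
\leq C(\abs{c_n}+\beta_n)H_n^{1/q}\norm{Q_nv}+C(\beta_nH_n+2^{-n})\norm v+o(\norm v),
\end{multline}
where $\alpha_n$, $\beta_n$, $c_n$, $A_n$ and $H_n$ are evaluated at $x$.

\begin{lemma}\label{lemma:lip}
The function $f$ is Lipschitz.
\end{lemma}
\begin{proof}
Fix $n$ and $x$, and sum \eqref{eq:expansion} over the indices $m<n$. The linear terms add up to $\sum_i\skp{V^i_nP_iv,e_d}$, which has modulus at most $C\norm v$ by Lemma~\ref{lemma:amplitude}(a). By Hölder's inequality, \eqref{eq:blocks}, Lemma~\ref{lemma:clock}(b) and $\beta_m\leq1$,
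\[
\sum_m(\abs{c_m}+\beta_m)H_m^{1/q}\norm{Q_mv}\leq\Big(\sum_m(\abs{c_m}+\beta_m)^qH_m\Big)^{1/q}\norm v\leq C\norm v.
\]
Lemma~\ref{lemma:clock}(b) also gives $\sum_m(\beta_mH_m+2^{-m})\leq C$. Thus $\abs{f_n(x+v)-f_n(x)}\leq C\norm v+o(\norm v)$ at every point $x$. It follows that each $f_n$ is $C$-Lipschitz, and hence so is $f$.
\end{proof}

\subsection{Points of differentiability of $f$.}
We first show that the clock cannot stop at a point of differentiability.

\begin{lemma}\label{lemma:runs}
If $x\in\Diff(f)$, then $\tau_n(x)\to\infty$.
\end{lemma}
\begin{proof}
Suppose that $\tau_n(x)$ has a finite limit $\tau$, and choose $i$ with $\chi_i(\tau)>0$. In this proof $n\geq i$ tends to infinity through the indices with $i(n)=i$. Then $\beta_n(x)\to\beta:=e^{-\tau}\chi_i(\tau)>0$.

Choose $j_n\in\Z^d$ within distance $\sqrt d$ of $P_ix/r_n$. We claim that there are points $x_n$ with
\[
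\norm{x_n-x}=O(r_n),\qquad Q_nx_n/r_n\in W_{j_n},\qquad P_ix_n/r_n=j_n.
\]
Indeed, by Lemma~\ref{lemma:labels} we can achieve the second condition by adding a suitable vector $10r_ny_l$ to $x$. We then achieve the third by adding a vector of $N$ of norm $O(r_n)$, using a fixed linear right inverse of $P_i|_N$. This does not change the value of $Q_n$.

For $g\colon X\to\R$ write
\[
\Delta_ng=g(x_n+r_nu_i)+g(x_n-r_nu_i)-2g(x_n).
\]
Fréchet differentiability of $f$ at $x$ implies $\Delta_nf=o(r_n)$. By \eqref{eq:taylor}, \eqref{eq:scales} and \eqref{eq:tail},
\[
\abs{\Delta_nf_n}\leq2L_n\norm{u_i}r_n^2=o(r_n),\qquad\abs{\Delta_n(f-f_{n+1})}\leq Cr_{n+1}=o(r_n).
\]
Hence $\Delta_n\varphi_n=o(r_n)$.

On the other hand, consider the three points $x_n+sr_nu_i$ with $s\in\{-1,0,1\}$. There we have $G_n=F(se_d)$ and $H_n=h(se_d)$, by Lemma~\ref{lemma:G}(c). The values of $\alpha_n$ and $\beta_n$ at these points differ from their values at $x$ by $O(L_nr_n)=o(1)$. As $F$ is odd, we obtain
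\[
\frac{\Delta_n\varphi_n}{r_n}\longrightarrow2\beta\left(h(e_d)-h(0)\right)\neq0,
\]
a contradiction.
\end{proof}

\paragraph{The sets $U(i,R,J)$.} For $i,J\in\N$ and $R>0$, let $U(i,R,J)$ be the set of points $x\in X$ which satisfy at least one of the following conditions.
\begin{enumerate}
\item[(U1)] $\abs{M^i_n(x)}>R$ for some $n$.
\item[(U2)] There are integers $J\leq m_1<n_1\leq m_2<n_2\leq\dots\leq m_J<n_J$ such that each pair $(m,n)=(m_l,n_l)$ satisfies
\[
\tr\left(M^i_n(x)-M^i_m(x)\right)>\frac12,\qquad\abs{[M^i_n(x)-M^i_m(x)]}<\frac1J.
\]
\end{enumerate}
These sets are open, since the mappings $M_n^i$ are continuous.

\begin{lemma}\label{lemma:cover}
$\Diff(f)\subseteq U(i,R,J)$ for all $i$, $R$ and $J$.
\end{lemma}
\begin{proof}
Let $x\in\Diff(f)$ fail (U1). We verify (U2), evaluating all functions at $x$. For $n\geq i$, the estimates \eqref{eq:taylor}, \eqref{eq:scales} and \eqref{eq:tail} give
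\[
\abs{\partial_{u_i}f_n(x)-\frac{f(x+\lambda_nu_i)-f(x)}{\lambda_n}}\leq L_n\norm{u_i}\lambda_n+\frac{Cr_n}{\lambda_n}\longrightarrow0.
\]
Therefore the sequence $(\partial_{u_i}f_n(x))_n$ converges.

Let $\nu\geq3$ satisfy $i(\nu)=i$. By Lemma~\ref{lemma:runs}, there is a first index $m=m(\nu)$ with $\tau_m\geq2^\nu$ and a first index $n=n(\nu)$ with $\tau_n\geq\frac54\cdot2^\nu$. Both thresholds are exceeded by less than $1$. Hence $m<n$, and the intervals $[m,n)$ which belong to different $\nu$ are disjoint. As $\nu\to\infty$ we have $m\to\infty$ and, by \eqref{eq:sigma}, $\sigma_i(\tau_m)\to0$ and $\sigma_i(\tau_n)\to1$. Lemma~\ref{lemma:clock}(c) yields
\begin{equation}\label{eq:trace_jump}
\tr(M^i_n-M^i_m)\longrightarrow1.
\end{equation}

For $m\leq l<n$ we have $\tau_l\in I_\nu$, so that $\alpha_l=0$ unless $i(l)=i$. Apply \eqref{eq:expansion} in the direction $u_i$, recalling that $Q_lu_i=0$ and $P_iu_i=e_d$. Summing over these $l$, we get
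\[
\abs{\partial_{u_i}f_n-\partial_{u_i}f_m-[V^i_n-V^i_m]}\leq C\norm{u_i}\sum_{l\geq m}(\beta_lH_l+2^{-l})\longrightarrow0.
\]
Thus $[V^i_n-V^i_m]\to0$. Since (U1) fails, Lemma~\ref{lemma:amplitude}(b) applies and shows that $[M^i_n-M^i_m]\to0$. Together with \eqref{eq:trace_jump}, this shows that any $J$ sufficiently large values of $\nu$ with $i(\nu)=i$ provide the pairs required in (U2).
\end{proof}

\subsection{Pure Unrectifiability.}\label{sec:pu}
By an \emph{$i$-graph} we mean a Lipschitz mapping $\gamma\colon\R^k\to X$ with $\pi_i\gamma(t)=t$ for all $t$. The central estimate of the paper says that the sets $U(i,R,J)$ are uniformly small on $i$-graphs.

\begin{proposition}\label{prop:graphs}
For all $i\in\N$ and $\Lambda,\varepsilon>0$ there are $R$ and $J$ such that
\[
\leb\left(\Omega\cap\gamma^{-1}(U(i,R,J))\right)\leq\varepsilon
\]
for every $\Lambda$-Lipschitz $i$-graph $\gamma$ and every integer translate $\Omega$ of $[0,1)^k$.
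\end{proposition}
\begin{proof}
In this proof $C$ may also depend on $\Lambda$, but not on $\gamma$ or $\Omega$. We regard $\Omega$ with Lebesgue measure as a probability space. Let $\cF_n$ be the $\sigma$-algebra generated by the dyadic cubes of side $\lambda_n$, and let $\Exp_n$ denote conditional expectation with respect to $\cF_n$. Functions on $X$ are viewed as functions on $\Omega$ by composition with $\gamma$, and we write $M_n$ for $M^i_n\circ\gamma$.

As $X$ is reflexive, $\gamma$ is differentiable almost everywhere. The derivative $B=D(P_i\circ\gamma)$ is a $d\times k$ matrix with $\abs B\leq C$, whose first $k$ rows form the identity. The same is true of $B_n=\Exp_nB$. By orthogonality of martingale differences,
\begin{equation}\label{eq:B}
\sum_n\Exp\abs{B_{n+1}-B_n}^2\leq C.
\end{equation}
Put
\[
Y_n=\Exp_n(M_nB),\qquad Z_n=(Y_n,\,B_n-B_1).
\]
Then $Z_1=0$. We will check that $(Z_n)$ satisfies the hypotheses of Lemma~\ref{lemma:martingale} in the Appendix.

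\emph{Size of the increments.} By \eqref{eq:scales}, the oscillation of $M_n$ on each cube of $\cF_n$ is at most $C2^{-n}$. Therefore
\begin{equation}\label{eq:Y}
\abs{Y_n-M_nB_n}\leq C2^{-n}.
\end{equation}
The matrix $M_n$ is symmetric and $\abs{\tr M_n}\leq C$. So Lemma~\ref{lemma:matrix} provides a constant $C_0=C_0(k,p,\Lambda)$ with
\begin{equation}\label{eq:M_by_Z}
\abs{M_n}\leq C_0(1+\abs{Z_n}).
\end{equation}
By \eqref{eq:Y} again,
\[
\abs{Y_{n+1}-Y_n}\leq\abs{M_n}\abs{B_{n+1}-B_n}+C\abs{M_{n+1}-M_n}+C2^{-n},
\]
and $\abs{M_{n+1}-M_n}^2\leq Cc_n^2H_n$ by Lemma~\ref{lemma:G}(b). Consequently
\[
\abs{Z_{n+1}-Z_n}^2\leq(1+\abs{Z_n}^2)\,\xi_n,\qquad\xi_n:=C\left(\abs{B_{n+1}-B_n}^2+c_n^2H_n+4^{-n}\right).
\]
From \eqref{eq:B} and Lemma~\ref{lemma:clock}(b) we obtain $\sum_n\Exp\xi_n\leq C$.

\emph{Size of the drift.} We have
\[
\Exp_n(Z_{n+1}-Z_n)=\left(\Exp_n\big((M_{n+1}-M_n)B\big),\,0\right).
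\]
This vanishes unless $i(n)=i$, in which case its first component is $\Exp_n(c_nA_nB)$. In that case consider the Lipschitz mapping $g=(r_nc_nG_n)\circ\gamma$. Since $\abs g\leq Cr_n$, integration along lines parallel to the axes gives
\[
\abs{\Exp_n(Dg)}\leq Cr_n/\lambda_n=C2^{-n}.
\]
By Lemma~\ref{lemma:G}(d) and $L_nr_n\leq2^{-n}$, we have almost everywhere
\[
\abs{Dg-c_nA_nB}\leq C\abs{c_n}H_n^{1/q}\sum_{l=1}^k\norm{Q_n\partial_l\gamma}+C2^{-n}.
\]
The sum over $n$ of the right hand sides is at most $C$, by Hölder's inequality, Lemma~\ref{lemma:clock}(b) and \eqref{eq:blocks}. Hence
\[
\sum_n\Exp\abs{\Exp_n(Z_{n+1}-Z_n)}\leq C.
\]

\emph{Choice of $R$ and $J$.} Lemma~\ref{lemma:martingale} now applies with a constant $K=K(k,p,\Lambda)$. By its first part, there is $R'=R'(K,\varepsilon)$ such that the event
\[
\Omega'=\Big\{\sup_n\abs{Z_n}\leq R'\Big\}
\]
has probability at least $1-\varepsilon/2$. Put $R=C_0(1+R')$.

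Let $t\in\Omega'$ and $\gamma(t)\in U(i,R,J)$. By \eqref{eq:M_by_Z}, condition (U1) fails at $\gamma(t)$, so (U2) holds. Let $(m,n)$ be one of the $J$ pairs which it provides. From the identity
\[
(M_n-M_m)B_n=M_nB_n-M_mB_m-M_m(B_n-B_m)
\]
and \eqref{eq:Y} we get $\abs{(M_n-M_m)B_n}\leq(1+R)\abs{Z_n-Z_m}+C2^{-J}$ at $t$. We apply Lemma~\ref{lemma:matrix} once more, this time using the bound on $[M_n-M_m]$. It gives
\[
\frac12<\tr(M_n-M_m)\leq\sqrt d\,\abs{M_n-M_m}\leq C_1\left((1+R)\abs{Z_n-Z_m}+\frac1J\right),
\]
with $C_1=C_1(k,p,\Lambda)$. If $J\geq4C_1$, it follows that $\abs{Z_n-Z_m}\geq\eta:=(4C_1(1+R))^{-1}$.

Thus the sequence $(Z_n(t))$ makes at least $J$ jumps of size $\eta$. By the second part of Lemma~\ref{lemma:martingale} and Markov's inequality, the set of such $t\in\Omega'$ has measure at most $C_2/J$, where $C_2$ depends only on $K$, $R'$ and $\eta$. Any $J\geq\max\{4C_1,2C_2/\varepsilon\}$ has the required property.
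\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The function $f$ is Lipschitz by Lemma~\ref{lemma:lip}. By Lemma~\ref{lemma:cover} and Proposition~\ref{prop:graphs}, the preimage of $\Diff(f)$ under any $i$-graph has measure zero.

Now let $\gamma\colon\R^k\to X$ be an arbitrary Lipschitz mapping. By the area formula \cite{Kirchheim}, the set where $\gamma$ is not differentiable, or has a derivative of rank less than $k$, has an $\mathcal H^k$-null image. At each of the remaining points, the density of $(P_i)$ provides an $i$ for which $D(\pi_i\circ\gamma)$ is invertible. By \cite[3.2.2]{Federer}, these points can be covered by countably many sets $E$, on each of which some $\pi_i\circ\gamma$ is bi-Lipschitz.

Fix such $E$ and $i$. The Lipschitz mapping $\gamma\circ(\pi_i\circ\gamma|_E)^{-1}$ is defined on a subset of $\R^k$, so it has a Lipschitz extension $\widetilde\gamma\colon\R^k\to X$; see \cite{JLS}. If $\Gamma$ is a linear right inverse of $\pi_i$, then
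\[
t\mapsto\widetilde\gamma(t)+\Gamma\left(t-\pi_i\widetilde\gamma(t)\right)
\]
is an $i$-graph whose image contains $\gamma(E)$. Hence $\mathcal H^k(\Diff(f)\cap\gamma(E))=0$, and $\Diff(f)$ is purely $k$-unrectifiable.

Finally, let $k=1$ and let $x^*$, $\delta$ and $\varepsilon$ be as in \eqref{eq:upu}. Choose $i$ with $\norm{\pi_i-x^*}<\delta/2$, choose $v\in X$ with $\pi_iv=1$, and put $\Lambda=\max\{2/\delta,\norm v\}$. For $m\in\Z$ let $U_m$ be the set given by Proposition~\ref{prop:graphs} with $2^{-\abs m}\delta\varepsilon/12$ in place of $\varepsilon$. The open set
\[
U=\bigcup_{m\in\Z}\{x\in U_m\colon\abs{\pi_ix-m}<1\}
\]
contains $\Diff(f)$, and its preimage under any $\Lambda$-Lipschitz $i$-graph has measure at most $\delta\varepsilon/2$. If $\gamma$ is a curve as in \eqref{eq:upu}, then $(\pi_i\circ\gamma)'\geq\delta/2$ almost everywhere. So $\gamma\circ(\pi_i\circ\gamma)^{-1}$, prolonged by two half-lines parallel to $v$, is a $\Lambda$-Lipschitz $i$-graph. Since $(\pi_i\circ\gamma)^{-1}$ is $(2/\delta)$-Lipschitz, we conclude that $\leb(\gamma^{-1}(U))\leq\varepsilon$.
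\end{proof}

\subsection{Proof of Theorem~\ref{thm:curves}.}
For part (b) we need the two-dimensional mean value estimate of Lindenstrauss, Preiss and Ti\v{s}er, which holds in spaces with modulus of smoothness of power type $2$. We state the case that we use; see \cite[Chapter~13]{LPT}, and \cite[Chapter~16]{LPT} for Hilbert space.

\begin{theorem}[\cite{LPT}]\label{thm:LPT}
Let $X$ be $\ell_p$ or $L_p[0,1]$ with $2\leq p<\infty$, let $g=(g_1,g_2)\colon X\to\R^2$ be Lipschitz, and let $v_1,v_2\in X$. Then $\partial_{v_1}g_1+\partial_{v_2}g_2$ has the same infimum over the points of Fréchet differentiability of $g$ as over its points of Gâteaux differentiability.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Part (a) is the case $k=1$ of Theorem~\ref{thm:main}.

For (b), suppose that $p\geq2$ and that $\Diff(f)$ is uniformly purely unrectifiable for some Lipschitz $f\colon X\to\R$. Take $e\in X$ and $x^*\in X^*$ with $x^*(e)=\norm e=\norm{x^*}=1$. Let $U\supseteq\Diff(f)$ be an open set satisfying \eqref{eq:upu} with $\delta=\frac12$ and $\varepsilon=1$. We use the width function of Alberti, Csörnyei and Preiss~\cite{ACP},
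\[
\omega(x)=\sup\left(\leb(\gamma^{-1}(U))-s\right).
\]
The supremum is taken over all $s\geq0$ and all curves $\gamma$ as in \eqref{eq:upu} which end at $x+se$. Clearly $0\leq\omega\leq1$.

If $\norm{y-x}=r$, then the vector $v=y-x+3re$ satisfies $x^*(v)\geq2r\geq\norm v/2$. Any curve ending at $x+se$ can therefore be prolonged to $y+(s+3r)e$. Thus $\omega(y)\geq\omega(x)-3r$, and $\omega$ is Lipschitz.

Next, suppose that $t>0$ and $[x,x+te]\subseteq U$, and let $(\gamma,s)$ compete in the definition of $\omega(x)$. If $s\geq t$, then $(\gamma,s-t)$ competes for $\omega(x+te)$. If $s<t$, we obtain a competitor by prolonging $\gamma$ to $x+te$ at unit speed and replacing $s$ by $0$. In both cases the value increases by $t$, so $\omega(x+te)\geq\omega(x)+t$.

Every point of Fréchet differentiability of $g=(f,\omega)$ lies in $U$, so $\partial_e\omega\geq1$ at all such points. However, $g$ is Gâteaux differentiable outside a Gauss null set \cite[Chapter~6]{BL}. By Fubini's Theorem, it is therefore Gâteaux differentiable at almost every point of some line parallel to $e$. Since $\omega$ is bounded, $\partial_e\omega<1$ at one of these points. This contradicts Theorem~\ref{thm:LPT} with $v_1=0$ and $v_2=e$.
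\end{proof}

\appendix
\section{Appendix}
\subsection{Symmetric Matrices}
\begin{lemma}\label{lemma:matrix}
Let $B$ be a $d\times k$ matrix with $\abs B\leq b$, whose first $k=d-1$ rows form the identity. Then every symmetric $d\times d$ matrix $M$ satisfies
\[
\abs M\leq C\left(\abs{MB}+\min\left\{\abs{\tr M},\abs{[M]}\right\}\right),
\]
where $C$ depends only on $d$ and $b$.
\end{lemma}
\begin{proof}
Let $y\in\R^k$ be the last row of $B$. The unit vector $v=(-y,1)/\sqrt{1+\abs y^2}$ is orthogonal to the range of $B$, and $\Pi=I-vv^T$ is the orthogonal projection onto this range. Since $\abs{B\xi}\geq\abs\xi$ for all $\xi\in\R^k$, we can write $\Pi=BB^+$, where $B^+$ has operator norm at most $1$. By the symmetry of $M$, it follows that $\abs{\Pi M}=\abs{M\Pi}\leq\abs{MB}$. With $\theta=\skp{Mv,v}$ we have
\[
M=M\Pi+\Pi M(I-\Pi)+\theta vv^T,
\]
and so $\abs{M-\theta vv^T}\leq2\abs{MB}$. Taking the trace and the last diagonal entry of $M-\theta vv^T$ gives, respectively,
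\[
\abs\theta\leq\abs{\tr M}+2\sqrt d\abs{MB},\qquad\frac{\abs\theta}{1+b^2}\leq\abs{[M]}+2\abs{MB}.
\]
As $\abs M\leq\abs\theta+2\abs{MB}$, the lemma follows.
\end{proof}

\subsection{Martingale Theory}
For a sequence $Z=(Z_n)$ in a Euclidean space and $\eta>0$, let $\cJ_\eta(Z)$ be its number of jumps of size $\eta$. This is the supremum of those $J\geq0$ for which there are indices $m_1<n_1\leq\dots\leq m_J<n_J$ with $\abs{Z_{n_l}-Z_{m_l}}\geq\eta$ for all $l$. The following lemma combines standard stopping time arguments.

\begin{lemma}\label{lemma:martingale}
Let $(Z_n)_{n\geq1}$ be square integrable random vectors adapted to a filtration $(\cF_n)$, with $Z_1=0$. Put $D_n=\Exp_n(Z_{n+1}-Z_n)$. Suppose that there are random variables $\xi_n\geq0$ with
\[
\abs{Z_{n+1}-Z_n}^2\leq(1+\abs{Z_n}^2)\xi_n,\qquad\sum_n\Exp\left(\xi_n+\abs{D_n}\right)\leq K.
\]
Then, for all $R,\eta>0$, the event $\Omega'=\{\sup_n\abs{Z_n}\leq R\}$ satisfies
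\[
\Prob(\Omega')\geq1-\frac K{\log(1+R^2)},\qquad\Exp\left(\cJ_\eta(Z)\mathbf 1_{\Omega'}\right)\leq\frac{16K(1+R^2)}{\eta^2}+\frac{2K}\eta.
\]
\end{lemma}
\begin{proof}
Let $T=\inf\{n\colon\abs{Z_n}>R\}$, so that $\Omega'=\{T=\infty\}$. By concavity of the logarithm,
\[
\log(1+\abs{y+z}^2)\leq\log(1+\abs y^2)+\frac{2\skp{y,z}+\abs z^2}{1+\abs y^2}.
\]
Apply this with $y=Z_m$ and $z=Z_{m+1}-Z_m$ on the event $\{m<T\}\in\cF_m$, take expectations and sum over $m<n$. Since $2\abs y\leq1+\abs y^2$, we get
\[
\Exp\log\left(1+\abs{Z_{n\wedge T}}^2\right)\leq\sum_m\Exp\left(\abs{D_m}+\xi_m\right)\leq K.
\]
Thus $\Prob(T\leq n)\log(1+R^2)\leq K$ for all $n$, which proves the first assertion.

For the second, consider the martingale
\[
\widetilde Z_n=\sum_{m<n\wedge T}(Z_{m+1}-Z_m-D_m).
\]
It satisfies
\[
\Exp|\widetilde Z_n|^2\leq\sum_m\Exp\left(\mathbf 1_{\{m<T\}}\abs{Z_{m+1}-Z_m}^2\right)\leq K(1+R^2).
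\]
On $\Omega'$ we have $Z_n=\widetilde Z_n+\sum_{m<n}D_m$, and therefore
\[
\cJ_\eta(Z)\leq\cJ_{\eta/2}(\widetilde Z)+\frac2\eta\sum_m\abs{D_m}.
\]
Let $T_0=1$ and let $T_{l+1}$ be the first $n>T_l$ with $|\widetilde Z_n-\widetilde Z_{T_l}|\geq\eta/4$, or $\infty$ if there is none. If $m<n$ and $|\widetilde Z_n-\widetilde Z_m|\geq\eta/2$, then $(m,n]$ contains one of these times. So $\cJ_{\eta/2}(\widetilde Z)$ is at most the number of finite $T_l$ with $l\geq1$. By optional stopping, for every $n$,
\[
\frac{\eta^2}{16}\,\Exp\,\#\{l\geq1\colon T_l\leq n\}\leq\sum_{l\geq0}\Exp|\widetilde Z_{T_{l+1}\wedge n}-\widetilde Z_{T_l\wedge n}|^2=\Exp|\widetilde Z_n|^2\leq K(1+R^2).
\]
Letting $n\to\infty$ completes the proof.
\end{proof}

\end{document}
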